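\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Mbb}{\mathbb{M}}
\newcommand{\Co}{\mathscr{C}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\db}{\bar\partial}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}

\newtheorem{question}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
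\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{Local Solvability of Overdetermined Elliptic Systems:\\ a Counterexample to Spencer's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a formally integrable, overdetermined elliptic operator with smooth coefficients. Spencer conjectured that $Du=f$ is locally solvable whenever $f$ satisfies the compatibility conditions. We show that this is false in every dimension $d\ge4$, even for first order systems with constant principal symbol. For commuting systems with constant symbol, we adapt the dual Malgrange method of Street and Yao to give a necessary and sufficient algebraic condition under which the coefficients can always be made real analytic by a change of gauge. The conjecture holds for symbols which satisfy this condition. The counterexample with constant symbol does not satisfy it.
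\end{abstract}

\section{Introduction}
Fix an open set $\Omega\subseteq\R^d$ and a first order linear differential operator $D$ on $\Omega$, with smooth matrix coefficients and possibly more equations than unknowns. Assume that $D$ is \emph{elliptic}, meaning that its principal symbol is injective at every nonzero real covector. Assume also that $D$ is \emph{formally integrable}, meaning roughly that differentiating the equations produces no new constraints on jets of lower order (see Section \ref{Sec::Normal}). Our subject is the following question.

\begin{question}\label{Q::Solve}
Let $f$ be smooth, and suppose $Du=f$ has a formal power series solution at every point. Does $Du=f$ have a smooth solution near every point?
\end{question}

Spencer conjectured that the answer is yes, and more generally that the whole compatibility complex of $D$ is locally exact; see \cite{Spe69}, \cite[Chapter X, \S3]{BCG91}, \cite{Tar95}, and \cite{ST09}. The answer is yes when the coefficients are real analytic. This leads to a second question.

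\begin{question}\label{Q::Gauge}
When is there a local change of the unknowns, $u=H\tilde u$, after which the coefficients of the system are real analytic?
\end{question}

We answer Question \ref{Q::Solve} in the negative for every $d\ge4$. For commuting systems with constant principal symbol, we determine exactly those symbols for which Question \ref{Q::Gauge} always has an affirmative answer.

Besides the analytic case, the conjecture is known for elliptic involutive structures \cite{Nir57,Tre92}, which include the Dolbeault complex. It is also known for operators which satisfy the $\delta$-estimate, through work of Singer, Sweeney, and MacKichan \cite{Swe68,Mac71}. Without ellipticity, local solvability fails by Lewy's example \cite{Lew57}. We know of no earlier elliptic counterexample.

\subsection{Informal Statement of Results}
The systems we consider are lists of commuting operators $D_j=S_j+B_j(x)$, where the $S_j$ are the principal parts and the $B_j$ are square matrices. Suppose the $S_j$ have constant coefficients. The condition $[D_j,D_k]=0$ is then a nonlinear first order system for $B$. It is invariant under a group of gauge transformations, and one may hope that it becomes elliptic once the gauge is fixed. Theorem \ref{Thm::Gauge} gives a test in linear algebra for this. If the symbol passes the test, then $B$ is analytic in a suitable gauge, even if it was only H\"older continuous to begin with. If the symbol fails the test, then some $B$ is analytic in no gauge.

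The test fails in a particularly simple way on $\C^2$, with coordinates $(z,y)$, when $D_2=\partial_{\bar y}$. Here the coefficients of $D_1$ must be holomorphic in $y$, but they can depend on $z$ in any manner. We use this freedom as follows. Expand a putative solution $U$ in powers of $y$. For suitable $D_1$, the $k$th Taylor coefficient solves an elliptic equation in $z$ whose lower order terms carry positive powers of $k$. Thus coefficients which are very small in $C^\infty$ have a large effect when $k$ is large. We choose them so that, on a small disc, the transposed equation has a solution which decays from the center to the edge by a factor $e^{-Ck}$, with $C$ as large as we please. This forces the $k$th Taylor coefficient of $U$ to grow faster than Cauchy's estimates allow. The precise statement is Theorem \ref{Thm::Main}.

\subsection{Relation to Results of Street and Yao}
Street and Yao \cite{SY22} determined the best regularity which a frame of vector fields can have in any coordinate system. Their argument has three steps. They rescale so that the dual coframe is close to a constant one. They solve an elliptic equation for new coordinates in which the coframe obeys a divergence condition. Finally, they combine this condition with the structure equations to obtain an elliptic system for the coframe. This is a dual form of Malgrange's proof of the Newlander--Nirenberg theorem \cite{Mal69}, which Hill and Taylor \cite{HT03} had extended to rough structures. Malgrange also used his method for analytic elliptic Lie equations \cite{Mal72}.

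Section \ref{Sec::Gauge} carries out these three steps with $B$ in place of the coframe. Our divergence condition is a version of the Coulomb gauge \cite{Uhl82}. The new feature is that the last step may or may not produce an elliptic system, depending on the symbol. Deciding which case occurs gives our positive result. The counterexample with constant symbol falls in the non-elliptic case (Remark \ref{Rmk::Free}). The proof of Theorem \ref{Thm::Main} is logically independent of Section \ref{Sec::Gauge}.

\subsection{Smooth versus Analytic}
Several devices in the counterexample are classical ways of separating smooth equations from analytic ones. Disproving solvability with Gaussian approximate solutions of the transposed equation is due to H\"ormander \cite{Hor60}. Nirenberg \cite{Nir74} placed obstructions on a sequence of disjoint shrinking sets. Making an approximate solution exact by absorbing the error into the coefficients is the method behind the non-uniqueness examples of Pli\'s and Cohen; see \cite{Pli61} and \cite[Section 13.6]{Hor83}. Solutions with superexponential decay were built in this way by Meshkov \cite{Mes92}.

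None of these obstructs a single determined elliptic equation, which is always locally solvable. What we add is the use of the equation $\partial_{\bar y}U=0$. It turns one overdetermined system into infinitely many determined equations, all of which have to be solved on the same neighborhood with at most exponential bounds.

We do not treat dimensions $d\le3$. We also do not decide whether the conjecture holds on an open dense set, although it can fail on a set of positive measure.

\section{Normal Systems}\label{Sec::Normal}
In this section we introduce the systems which appear in the main results. The two lemmas are proved in Section \ref{Sec::Revisited}.

\subsection{Formal integrability}
Let $D$ be a first order operator acting on $\C^r$-valued functions. Let $J^l_x$ be the space of $l$-jets at $x$ of such functions, with $J_x^l=0$ for $l<0$. Let $R_{l,x}\subseteq J^l_x$ consist of the jets $u$ for which the $(l-1)$-jet of $Du$ vanishes at $x$. Following \cite{Gol67}, $D$ is \emph{formally integrable} if, for all $l\ge1$, the spaces $R_{l,x}$ form a vector bundle $R_l$ and the projection $R_{l+1}\to R_l$ is onto.

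\begin{defn}\label{Defn::Normal}
A \emph{normal system of rank $r$} is a list $D=(D_1,\dots,D_p)$ of operators of the form
\[
D_j=Z_j+\sum_{a=p+1}^dN_j^a(x)Z_a+B_j(x),\qquad 1\le j\le p.
\]
Here $Z_1,\dots,Z_d$ is a basis for the complex vector fields with constant coefficients on $\R^d$, and $N_j^a$ and $B_j$ are smooth functions with values in $\Mbb=\C^{r\times r}$. We say $D$ is \emph{integrable} if $[D_j,D_k]=0$ for all $j,k$.
\end{defn}

We write $\sigma_j(x,\xi)$ for the principal symbol of $D_j$, obtained by replacing $\partial_{x^a}$ with $\xi_a$. Thus $D$ is elliptic if and only if $\sigma_1,\dots,\sigma_p$ have no common null vector when $\xi\in\R^d\setminus0$. Distribution solutions of $Du=f$ are then smooth wherever $f$ is.

Let $e^1,\dots,e^p$ be a basis of $\C^p$ and let $\Lambda^q=\bigwedge^q\C^p$. If $D$ is integrable, then $\sum_je^j\wedge D_j$ has square zero. It defines the \emph{Koszul complex}
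\begin{equation}\label{Eqn::Koszul}
C^\infty(\Omega;\C^r)\to C^\infty(\Omega;\C^r\otimes\Lambda^1)\to\cdots\to C^\infty(\Omega;\C^r\otimes\Lambda^p)\to0.
\end{equation}

\begin{lemma}\label{Lemma::Formal}
Let $D$ be an integrable normal system.
\begin{enumerate}[(i)]
\item For all $x$ and $l$, the complex $J^l_x\to J_x^{l-1}\otimes\Lambda^1\to J_x^{l-2}\otimes\Lambda^2\to\cdots$ induced by \eqref{Eqn::Koszul} is exact in positive degrees.
\item $D$ is formally integrable. Every vector in $\C^r$ is the value at $x$ of a formal solution of $Du=0$ at $x$.
\item The system $D_ju=f_j$, $1\le j\le p$, has a formal solution at every point if and only if $D_jf_k=D_kf_j$ for all $j,k$.
\end{enumerate}
\end{lemma}

By (i), \eqref{Eqn::Koszul} is a compatibility complex for $D$, so its cohomology on germs is the Spencer cohomology of $D$ \cite{Gol67,Spe69}. We call \eqref{Eqn::Koszul} \emph{locally exact} if it is exact in positive degrees on germs of smooth sections at every point. For elliptic integrable normal systems, Spencer's conjecture asserts local exactness. We use the following special case of the analytic theorem.

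\begin{thm}[{\cite{Spe69}, \cite[Chapter X, \S3]{BCG91}}]\label{Thm::Analytic}
If an elliptic integrable normal system has real analytic coefficients, then \eqref{Eqn::Koszul} is locally exact.
\end{thm}

\subsection{Constant symbols and gauges}\label{Sec::Constant}
Let $S=(S_1,\dots,S_p)$ be an elliptic integrable normal system with constant coefficients and no zero order terms. Write
\[
S_j=\sum_{a=1}^dA_j^a\partial_{x^a},\qquad\sigma_j(\xi)=\sum_{a=1}^dA_j^a\xi_a.
\]
For a matrix valued function $M$, $S_jM$ denotes the function $\sum_aA_j^a\partial_{x^a}M$. Define a subalgebra of $\Mbb$ and a subspace of $\Mbb^p$ by
\begin{align*}
\af&:=\{M\in\Mbb:[A_j^a,M]=0\text{ for all }j,a\},\\
\Zc&:=\{(B_1,\dots,B_p)\in\Mbb^p:[A_j^a,B_k]=[A_k^a,B_j]\text{ for all }j,k,a\}.
\end{align*}
Expanding the commutator gives
\begin{equation}\label{Eqn::Commutator}
[S_j+B_j,S_k+B_k]=\sum_a\big([A_j^a,B_k]-[A_k^a,B_j]\big)\partial_{x^a}+S_jB_k-S_kB_j+[B_j,B_k].
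\end{equation}
Hence $S+B$ is integrable if and only if $B$ satisfies the \emph{structure equations}
\begin{equation}\label{Eqn::Structure}
B(x)\in\Zc\ \text{ for all }x,\qquad S_jB_k-S_kB_j+[B_j,B_k]=0\ \text{ for all }j,k.
\end{equation}
These make sense, as distributions, whenever $B$ is continuous.

\begin{defn}
A \emph{gauge} is a $C^1$ function $H$ whose values are invertible elements of $\af$. We set
\[
B_j^H:=H^{-1}(S_jH)+H^{-1}B_jH,\qquad\text{so that}\quad H^{-1}(S_j+B_j)H=S_j+B_j^H.
\]
\end{defn}

\begin{lemma}\label{Lemma::Invariance}
If $B$ is continuous and satisfies \eqref{Eqn::Structure}, then so does $B^H$, for every gauge $H$.
\end{lemma}

For non-integer $s>0$ we write $\Co^s$ for the H\"older space of order $s$.

\section{The Main Results}
Give $\C^2=\R^4$ the coordinates $(z,y)$, and write $\partial=\partial_z$ and $\db=\partial_{\bar z}$. Let $\sa,\sbb,\scc$ be smooth functions on $\C^2$ which are holomorphic in $y$. We take $D_2:=\partial_{\bar y}$, and let $D_1$ be either of the operators
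\begin{align}
D_1U&=\begin{pmatrix}\db U_1-\partial_yU_2\\ \db U_2-\partial_yU_3\\ \db U_3-\partial_yU_4-\partial U_5\\ \db U_4+\sbb U_1+\scc U_2\\ \db U_5+\sa U_1\end{pmatrix},\label{Eqn::Five}\\
D_1U&=\begin{pmatrix}\db U_1-\partial_yU_2\\ \db U_2+\partial(\sa U_1)+\sbb\,\partial_yU_1+\scc U_2\end{pmatrix}.\label{Eqn::Two}
\end{align}
The principal symbol of \eqref{Eqn::Five} is constant.

\begin{thm}\label{Thm::Main}
In both cases, $(D_1,D_2)$ is an elliptic integrable normal system. Let $K\subset\C$ be nonempty, closed, and nowhere dense. In both cases, one can choose $\sa,\sbb,\scc$, and a function $F\in C^\infty(\C^2;\C^r)$ with $D_2F=0$, so that the following holds. If $P\in K\times\C$, $g$ is a holomorphic function near $P$, and
\begin{equation}\label{Eqn::MainSystem}
D_1U=gF,\qquad D_2U=0
\end{equation}
has a distribution solution near $P$, then $g(P)=0$.
\end{thm}

In particular, the system $D_1U=F$, $D_2U=0$ has a formal solution at every point, by Lemma \ref{Lemma::Formal}, but it has no solution near any point of $K\times\C$.

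\begin{cor}\label{Cor::Spencer}
Spencer's conjecture is false in every dimension $d\ge4$. More precisely, on $\R^d$ there are elliptic integrable normal systems with constant principal symbol which have the following properties.
\begin{enumerate}[(i)]
\item For one of them, the first cohomology of \eqref{Eqn::Koszul} on germs at $0$ is infinite dimensional.
\item For another, the last component of every solution of $Du=0$ on a ball centered at $0$ vanishes identically, although formal solutions take all values.
\end{enumerate}
\end{cor}

\begin{rmk}
The rank in \eqref{Eqn::Two} cannot be lowered. An elliptic integrable normal system of rank one is an elliptic involutive structure together with a closed one form, and it is locally exact by \cite{Nir57} and \cite[Chapter VI]{Tre92}.
\end{rmk}

Our second result answers Question \ref{Q::Gauge}.

\begin{thm}\label{Thm::Gauge}
Let $S$ be as in Section \ref{Sec::Constant}. The following are equivalent:
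\begin{enumerate}[(a)]
\item For every $\alpha\in(0,1)$, and every $B\in\Co^\alpha$ which satisfies \eqref{Eqn::Structure} near a point, there is a $\Co^{\alpha+1}$ gauge $H$ near that point such that $B^H$ is real analytic.
\item For every smooth $B$ which satisfies \eqref{Eqn::Structure} near a point, there is a gauge $H$ near that point such that $B^H$ is real analytic.
\item If $\xi\in\R^d\setminus0$, $M\in\Mbb$, and $(\sigma_1(\xi)M,\dots,\sigma_p(\xi)M)\in\Zc$, then $M\in\af$.
\end{enumerate}
When these hold, \eqref{Eqn::Koszul} is locally exact for every smooth integrable system $S+B$.
\end{thm}

\begin{example}
On $\C^n$, $n\ge2$, let $S_j=\partial_{\bar z_j}+N\partial_{z_j}$, $1\le j\le n$, where $N$ is any nilpotent matrix. Then $\af$ is the commutant of $N$. The coefficient of $\partial_{z_j}$ in \eqref{Eqn::Commutator}, for $j\ne k$, shows that $B\in\Zc$ implies $B_k\in\af$ for every $k$. For $\xi\neq0$, some $\sigma_k(\xi)$ is an invertible element of $\af$, so (c) holds. Thus Jordan blocks in the symbol, of whatever size, are not by themselves an obstruction to solvability.
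\end{example}

\section{Normal Systems, Revisited}\label{Sec::Revisited}
We now prove the lemmas from Section \ref{Sec::Normal}. The first is a standard computation, which we include so that the hypotheses of the conjecture can be checked directly.

\begin{proof}[Proof of Lemma \ref{Lemma::Formal}]
Fix $x$. Let $t_1,\dots,t_p,s_{p+1},\dots,s_d$ be the complex valued affine functions which vanish at $x$ and are dual to $Z_1,\dots,Z_d$. Jets at $x$ are polynomials in $(t,s)$. Let $\mathcal K_l$ be the complex in (i). Let $\mathcal H_l$ be the kernel of the projection $\mathcal K_l\to\mathcal K_{l-1}$, which is onto. In degree $q$, $\mathcal H_l$ consists of homogeneous polynomials of degree $l-q$, and its differential is
\[
\sum_je^j\wedge(\partial_{t_j}+Y_j),\qquad Y_j:=\sum_{a>p}N_j^a(x)\partial_{s_a}.
\]
The second order part of $[D_j,D_k]$ vanishes, so the $Y_j$ commute.

The operator $Y:=\sum_jt_jY_j$ preserves total degree and lowers the degree in $s$. Hence $e^{-Y}$ is an automorphism of each space of homogeneous polynomials, and $(\partial_{t_j}+Y_j)e^{-Y}=e^{-Y}\partial_{t_j}$. So $\mathcal H_l$ is isomorphic to a homogeneous piece of the polynomial de Rham complex in $t$, with $s$ as a parameter. It is therefore exact in positive degrees, and $\dim H^0(\mathcal H_l)$ does not depend on $x$.

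The long exact sequence and induction on $l$ give (i), together with exact sequences
\[
0\to H^0(\mathcal H_l)\to R_{l,x}\to R_{l-1,x}\to0,\qquad l\ge1.
\]
Thus $R_l$ is the kernel of a smooth bundle map of constant rank, and $R_l\to R_{l-1}$ is onto. Since $R_{0,x}=\C^r$, this proves (ii).

If $D_jf_k=D_kf_j$, then (i) provides, for each $l$, an $l$-jet solving the system to order $l-1$ at $x$. Because $R_{l+1}\to R_l$ is onto, these jets can be chosen to extend one another. This gives a formal solution. The converse in (iii) follows from $[D_j,D_k]=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma::Invariance}]
Polarizing $[\sigma_j(\xi),\sigma_k(\xi)]=0$ gives $[A_j^a,A_k^b]=[A_k^a,A_j^b]$. Hence $(A_j^b\gamma)_{j=1}^p\in\Zc$ for every $b$ and every $\gamma\in\af$. We have $H^{-1}S_jH=\sum_bA_j^bH^{-1}\partial_{x^b}H$, and conjugation by $H$ preserves $\Zc$. So $B^H$ takes values in $\Zc$.

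Write $\Theta(B)_{jk}:=S_jB_k-S_kB_j+[B_j,B_k]$. If $H$ is smooth, and $B$ is smooth with values in $\Zc$, then \eqref{Eqn::Commutator} gives $\Theta(B^H)=H^{-1}\Theta(B)H$. By mollifying $B$, this identity extends to continuous $B$ with values in $\Zc$. Thus the lemma holds for smooth $H$. In general, approximate $H$ locally in $C^1$ by smooth gauges $H_n$. Then $B^{H_n}\to B^H$ locally uniformly, and so $\Theta(B^H)=\lim\Theta(B^{H_n})=0$ as distributions.
\end{proof}

\section{Analytic Gauges}\label{Sec::Gauge}
\subsection{Outline of the proof}
Give $\Mbb$ the Hilbert--Schmidt inner product, and let $\Pi:\Mbb\to\af$ be the orthogonal projection. The role of the codifferential in \cite{SY22} is played by
\[
\vartheta B:=\Pi\sum_{j,a}(A_j^a)^*\partial_{x^a}B_j.
\]
We first find a gauge with $\vartheta B^H=0$; this is possible for every $S$. We then show that, under condition (c), this equation and \eqref{Eqn::Structure} form an elliptic system. Both steps use the fact that
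\begin{equation}\label{Eqn::Positive}
\Big\langle\Pi\sum_j\sigma_j(\xi)^*\sigma_j(\xi)\gamma,\gamma\Big\rangle=\sum_j|\sigma_j(\xi)\gamma|^2>0,\qquad\gamma\in\af\setminus0,\quad\xi\in\R^d\setminus0,
\end{equation}
which follows from the ellipticity of $S$.

\subsection{The existence proposition}
\begin{prop}\label{Prop::Existence}
Let $\alpha\in(0,1)$ and let $B$ be $\Co^\alpha$ near $x_0$. There is a $\Co^{\alpha+1}$ gauge $H$ near $x_0$ with $\vartheta B^H=0$.
\end{prop}
\begin{proof}
Let $\T=(\R/8\Z)^d$, and fix $\chi\in C_c^\infty(\{|x|<2\})$ equal to $1$ on the unit ball. The function $\kappa\chi(x)B(x_0+\kappa x)$ has norm $O(\kappa)$ in $\Co^\alpha(\T)$ as $\kappa\to0$. The rescaling $B\mapsto\kappa B(x_0+\kappa\,\cdot)$ is compatible with the action of gauges and preserves the equation $\vartheta B=0$. It therefore suffices to treat $B\in\Co^\alpha(\T)$ of small norm.

By \eqref{Eqn::Positive}, the operator $\vartheta S$ is elliptic on $\af$-valued functions. Let $T$ be the Fourier multiplier $(\vartheta S)^{-1}\vartheta$ on $\T$, defined to vanish at frequency zero. Its symbol is smooth and homogeneous of degree $-1$ away from the origin. Hence $T:\Co^\alpha(\T;\Mbb^p)\to\Co^{\alpha+1}(\T;\af)$ is bounded \cite[Chapter 13, \S8]{Tay11}, and $\vartheta ST=\vartheta$.

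For $H=I+\gamma$ we have $B^H=S\gamma+Q(\gamma)$, where
\[
Q(\gamma)_j:=\big((I+\gamma)^{-1}-I\big)S_j\gamma+(I+\gamma)^{-1}B_j(I+\gamma).
\]
Suppose $\tau$ is small, $\|B\|_{\Co^\alpha}\le\tau^2$, and $\gamma,\gamma'$ lie in the closed ball of radius $\tau$ in $\Co^{\alpha+1}(\T;\af)$. Since $\Co^\alpha$ is an algebra,
\[
\|Q(\gamma)\|_{\Co^\alpha}\le C\tau^2,\qquad\|Q(\gamma)-Q(\gamma')\|_{\Co^\alpha}\le C\tau\|\gamma-\gamma'\|_{\Co^{\alpha+1}}.
\]
So $\gamma\mapsto-TQ(\gamma)$ is a contraction of that ball. Its fixed point satisfies $\vartheta B^H=-\vartheta STQ(\gamma)+\vartheta Q(\gamma)=0$.
\end{proof}

\subsection{The regularity proposition}
\begin{prop}\label{Prop::Regularity}
Assume Theorem \ref{Thm::Gauge} (c). If $B\in\Co^\alpha$, $\alpha\in(0,1)$, satisfies \eqref{Eqn::Structure} and $\vartheta B=0$ on an open set, then $B$ is real analytic there.
\end{prop}
\begin{proof}
On $\Zc$-valued functions, consider the constant coefficient operator
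\[
\Ec B:=\big((S_jB_k-S_kB_j)_{j<k},\ \vartheta B\big).
\]
We claim that its symbol is injective. Fix $\xi\in\R^d\setminus0$, write $\sigma_j=\sigma_j(\xi)$, and suppose $B\in\Zc$ satisfies
\[
\sigma_jB_k=\sigma_kB_j\ \text{ for all }j,k,\qquad\Pi\sum_j\sigma_j^*B_j=0.
\]
The $\sigma_j$ commute and have no common null vector, so $0\in\C^p$ is not one of their finitely many joint eigenvalues. Hence some combination $\sigma=\sum_jc_j\sigma_j$ is invertible. Set $M:=\sigma^{-1}\sum_jc_jB_j$. Then $\sigma B_k=\sigma_k\sum_jc_jB_j=\sigma\sigma_kM$, so $B_k=\sigma_kM$. By (c), $M\in\af$, and then \eqref{Eqn::Positive} gives $M=0$. This proves the claim.

The hypotheses say that $\Ec B=q(B)$, where $q$ is a quadratic polynomial. The operator $\Ec^*\Ec$ is determined and strongly elliptic. By interior Schauder estimates, $B\in\Co^s_{\mathrm{loc}}$ implies $B\in\Co^{s+1}_{\mathrm{loc}}$ for each non-integer $s>0$. Thus $B$ is a smooth solution of $\Ec^*\Ec B=\Ec^*q(B)$. Smooth solutions of analytic nonlinear elliptic systems are real analytic \cite{Mor58}.
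\end{proof}

\subsection{The proof of Theorem \ref{Thm::Gauge}}
\begin{proof}
(c)$\Rightarrow$(a): Take $H$ from Proposition \ref{Prop::Existence}. By Lemma \ref{Lemma::Invariance}, Proposition \ref{Prop::Regularity} applies to $B^H$. The implication (a)$\Rightarrow$(b) is immediate.

(b)$\Rightarrow$(c): Let $\xi$ and $M$ be as in (c), and write $\sigma_j=\sigma_j(\xi)$. Multiplying $[A_j^a,\sigma_kM]=[A_k^a,\sigma_jM]$ by $\xi_a$ and summing gives
\begin{equation}\label{Eqn::Symmetric}
\sigma_jM\sigma_k=\sigma_kM\sigma_j.
\end{equation}
Choose $\phi\in C^\infty(\R)$ with $\phi=0$ on $(-\infty,0]$ and $\phi'>0$ on $(0,\infty)$, and set $B_j(x):=\phi'(x\cdot\xi)\sigma_jM$. This takes values in $\Zc$. Also $S_jB_k=S_kB_j$ because the $\sigma_j$ commute, and $[B_j,B_k]=0$ by \eqref{Eqn::Symmetric}. So $B$ satisfies \eqref{Eqn::Structure}. The matrix function $W(x):=\exp(-\phi(x\cdot\xi)M)$ solves $(S_j+B_j)W=0$.

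By (b), there is a gauge $H$ on a ball centered at $0$ such that $B^H$ is analytic. Then $H^{-1}W$ solves the analytic elliptic system $(S_j+B_j^H)(H^{-1}W)=0$, so it is analytic. It equals $H^{-1}$, and hence lies in $\af$, where $x\cdot\xi<0$. By analytic continuation it lies in $\af$ on the whole ball, and so does $W$. Differentiating $W$ at a point with $x\cdot\xi>0$ shows that $MW\in\af$ there. Hence $M\in\af$.

Finally, assume (a) and let $B$ be smooth. The gauge satisfies $S_jH=HB_j^H-B_jH$, so it is smooth by elliptic regularity. Multiplication by $H$ identifies the Koszul complex of $S+B^H$ with that of $S+B$, and Theorem \ref{Thm::Analytic} completes the proof.
\end{proof}

\begin{rmk}\label{Rmk::Free}
Suppose $p=2$ and $S_2=\partial_{\bar y}$ on $\C^2$. Then $(B_1,0)\in\Zc$ for every $B_1\in\Mbb$, and $\sigma_2(\xi)=0$ when $\xi$ is a real combination of $dz$ and $d\bar z$. So (c) fails unless $\af=\Mbb$, that is, unless the symbol of $S_1$ is scalar. For $B=(B_1,0)$, the structure equations reduce to $\partial_{\bar y}B_1=0$, and they place no restriction on the dependence on $z$. The system \eqref{Eqn::Five} is of this form. Failure of (c) does not in itself prevent solvability, as determined systems show. The rest of the paper is concerned with choosing the free coefficients.
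\end{rmk}

\section{The Key Estimate}\label{Sec::Key}
Throughout this section $m\in\{2,4\}$. The value $m=4$ will be used for \eqref{Eqn::Five}, and $m=2$ for \eqref{Eqn::Two}. For each integer $k\ge1$, let $\nu_1,\nu_2,\nu_3$ be given numbers, depending on $k$, with
\begin{equation}\label{Eqn::Nu}
\nu_1\ge k^{m/2},\qquad\nu_2\ge k^{m/2+1},\qquad\nu_3\ge1,\qquad\nu_1,\nu_2,\nu_3\le(k+3)^3.
\end{equation}
For $a,b,c\in C^\infty(\C)$, define
\begin{equation}\label{Eqn::L}
\Lc_ku:=\db^mu+\nu_1\partial(au)+\nu_2bu+\nu_3c\,\db u.
\end{equation}
Its transpose with respect to the bilinear pairing $\int_\C uv$ is
\begin{equation}\label{Eqn::Lt}
\Lc_k^tv=\db^mv-\nu_1a\,\partial v+(\nu_2b-\nu_3\db c)v-\nu_3c\,\db v.
\end{equation}

\begin{prop}\label{Prop::Key}
Fix an open disc $\Delta\subset\C$, an integer $n\ge1$, and $\eps>0$. For all sufficiently large $k$, there are $a,b,c,\varphi\in C_c^\infty(\Delta)$ such that
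\begin{enumerate}[(i)]
\item $\|a\|_{C^n}+\|b\|_{C^n}+\|c\|_{C^n}\le\eps$;
\item $\|\varphi\|_{L^2}=1$ and $\|\varphi\|_{C^n}\le e^k$;
\item $\|\Lc_k^t\varphi\|_{L^1}\le e^{-(2n+1)k}$.
\end{enumerate}
\end{prop}

We first construct a solution with Gaussian decay for a model equation on $\C$. We then rescale it.

\subsection{The model equation}
In this subsection the variable is $w\in\C$, and $\partial$, $\db$ refer to $w$. Let $\Gamma:=\Z+i\Z$.

\begin{lemma}\label{Lemma::Model}
Fix an integer $L\ge1$. For all sufficiently small $h>0$, there are $V,\beta_0,\beta_1\in C^\infty(\C)$ such that
\begin{equation}\label{Eqn::Model}
\big(h\db^m+\partial+\pi\bar w+\beta_0+\beta_1\db\big)V=0.
\end{equation}
For every $N$, they satisfy
\begin{gather}
\|\beta_0\|_{C^N(\C)}+\|\beta_1\|_{C^N(\C)}\le C_Nh^{L+1},\label{Eqn::Beta}\\
|\nabla^NV(w)|\le C_N(1+|w|)^Ne^{-\pi|w|^2/2},\qquad\int_{|w|<1}|V|^2\ge c_0.\label{Eqn::Decay}
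\end{gather}
The constants $C_N$ and $c_0>0$ do not depend on $h$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the Weierstrass sigma function of $\Gamma$ \cite[Chapter XX]{WW27}. It is entire, its zeros are simple, and
\[
\Sigma(w+\omega)=\pm e^{\pi\bar\omega(w+\omega/2)}\Sigma(w),\qquad\omega\in\Gamma,
\]
where the sign depends only on $\omega$. (The constant $\pi\bar\omega$ comes from Legendre's relation and the symmetry $\Sigma(iw)=i\Sigma(w)$.) Set
\[
G(w):=e^{-\pi|w|^2}\overline{\Sigma(w)}.
\]
Then $(\partial+\pi\bar w)G=0$. The functions $G$ and $\db G$ have no common zero, since $\db G=e^{-\pi|w|^2}\overline{\Sigma'}$ wherever $G=0$. Moreover $\Phi=G$ satisfies
\begin{equation}\label{Eqn::Quasi}
\Phi(w+\omega)=\pm e^{-\pi\bar\omega w-\pi|\omega|^2/2}\Phi(w),\qquad\omega\in\Gamma.
\end{equation}
The factor in \eqref{Eqn::Quasi} is holomorphic in $w$. So every $\db^lG$ satisfies \eqref{Eqn::Quasi} as well, with the same signs.

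Since $[\partial+\pi\bar w,\db]=-\pi$, we have $(\partial+\pi\bar w)\db^lG=-\pi l\,\db^{l-1}G$. Put $\gamma:=h/(\pi(m+1))$ and
\[
V:=\sum_{l=0}^L\frac{\gamma^l}{l!}\db^{(m+1)l}G.
\]
Then
\[
(\partial+\pi\bar w)V=-h\,\db^m\sum_{l=0}^{L-1}\frac{\gamma^l}{l!}\db^{(m+1)l}G,
\]
and therefore
\[
(h\db^m+\partial+\pi\bar w)V=\frac{h\gamma^L}{L!}\db^{(m+1)L+m}G=:E.
\]

Let $Q$ be the closed unit square. As $h\to0$, $V\to G$ in $C^N(Q)$ for every $N$. So, for small $h$, the function $\rho:=|V|^2+|\db V|^2$ is bounded below on $Q$ by a positive constant independent of $h$. Both $V$ and $\db V$ satisfy \eqref{Eqn::Quasi}, and so $\rho>0$ on $\C$. Define
\[
\beta_0:=-E\,\overline V/\rho,\qquad\beta_1:=-E\,\overline{\db V}/\rho.
\]
Then $\beta_0V+\beta_1\db V=-E$, which is \eqref{Eqn::Model}. Because $E$ also satisfies \eqref{Eqn::Quasi}, the functions $\beta_0$ and $\beta_1$ are $\Gamma$-periodic. On $Q$, $\|E\|_{C^N}\le C_Nh^{L+1}$, and \eqref{Eqn::Beta} follows.

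The factor in \eqref{Eqn::Quasi} has modulus $e^{-\pi(|w+\omega|^2-|w|^2)/2}$, and each derivative in $w$ multiplies it by $O(|\omega|)$. Differentiating \eqref{Eqn::Quasi} for $\Phi=V$ and $w\in Q$ gives the first estimate in \eqref{Eqn::Decay}. The second holds because $V\to G$ locally uniformly and $G$ has only isolated zeros.
\end{proof}

\subsection{The scaling argument}
\begin{proof}[Proof of Proposition \ref{Prop::Key}]
Write $\Delta=\{|z-z_0|<3\delta\}$. Fix $\chi\in C_c^\infty(\Delta)$ equal to $1$ on $\{|z-z_0|\le2\delta\}$. Fix $\psi\in C_c^\infty(\{|z-z_0|<2\delta\})$ equal to $1$ on $\{|z-z_0|\le\delta\}$. Implicit constants below may depend on these choices and on $n$, but not on $k$. Set
\[
L:=2(m+n)+1,\qquad h:=k^{-1/4},\qquad\lambda:=\Big(\frac{(4n+4)k}{\pi\delta^2}\Big)^{1/2},\qquad w:=\lambda(z-z_0).
\]
For large $k$, let $V,\beta_0,\beta_1$ be given by Lemma \ref{Lemma::Model}, and put $v(z):=V(w)$. Multiplying \eqref{Eqn::Model} by $\lambda^m/h$ gives, in the variable $z$,
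\begin{equation}\label{Eqn::Scaled}
\db^mv+\frac{\lambda^{m-1}}h\partial v+\frac{\lambda^m}h\big(\pi\bar w+\beta_0(w)\big)v+\frac{\lambda^{m-1}}h\beta_1(w)\db v=0.
\end{equation}
Define
\[
a:=-\chi\frac{\lambda^{m-1}}{h\nu_1},\qquad b:=\chi\frac{\lambda^m}{h\nu_2}\big(\pi\bar w+\beta_0(w)-(\partial_{\bar w}\beta_1)(w)\big),\qquad c:=-\chi\frac{\lambda^{m-1}}{h\nu_3}\beta_1(w).
\]
Comparing \eqref{Eqn::Lt} with \eqref{Eqn::Scaled}, we see that $\Lc_k^tv=0$ on $\{|z-z_0|<2\delta\}$.

We turn to (i). Recall that $\lambda$ is a constant multiple of $k^{1/2}$. By \eqref{Eqn::Nu},
\[
\frac{\lambda^{m-1}}{h\nu_1}=O(k^{-1/4}),\qquad\frac{\lambda^{m+1}}{h\nu_2}=O(k^{-1/4}).
\]
The first estimate bounds $a$ in $C^n$. The second bounds the part of $b$ which contains $\bar w=\lambda\,\overline{(z-z_0)}$. By \eqref{Eqn::Beta}, the rest of $b$, and $c$, have $C^n$ norm
\[
O(h^{-1}\lambda^{m+n}h^{L+1})=O(k^{(m+n)/2-L/4})=O(k^{-1/4}).
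\]
So (i) holds for large $k$.

Set $\varphi:=\psi v/\|\psi v\|_{L^2}$. Once $\lambda\delta\ge1$, \eqref{Eqn::Decay} gives $\|\psi v\|_{L^2}\ge c_0^{1/2}\lambda^{-1}$. It also gives $\|\psi v\|_{C^n}=O(\lambda^n)$. This proves (ii) for large $k$.

Since $\Lc_k^tv=0$ near the support of $\psi$, the function $\Lc_k^t\varphi$ is supported in the annulus $\delta\le|z-z_0|\le2\delta$. On this annulus,
\[
e^{-\pi|w|^2/2}\le e^{-\pi\lambda^2\delta^2/2}=e^{-(2n+2)k}.
\]
The coefficients of $\Lc_k^t$ are $O(k^3)$, by (i) and \eqref{Eqn::Nu}. Hence \eqref{Eqn::Decay} gives $\|\Lc_k^t\varphi\|_{L^1}=O(k^Ce^{-(2n+2)k})$ for some fixed $C$, and (iii) holds for large $k$.
\end{proof}

\section{The Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{Thm::Main}]
Both systems are normal, with $(Z_1,Z_2,Z_3,Z_4)=(\partial_{\bar z},\partial_{\bar y},\partial_z,\partial_y)$. They are integrable because the coefficients of $D_1$ are holomorphic in $y$.

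To check ellipticity, let $\xi\ne0$ be a real covector. If $\xi(\partial_{\bar y})\ne0$, then $\sigma_2$ is invertible. Otherwise $\xi(\partial_y)=0$ as well, and so $\xi(\partial_{\bar z})\neq0$. In this case $\sigma_1$ is a triangular matrix with $\xi(\partial_{\bar z})$ on the diagonal, so it is invertible.

\medskip\noindent\textbf{The coefficients.}
Choose points $(z_n',y_n)\in K\times\C$, $n\ge1$, with $|y_n|\le n$, such that every point of $K\times\C$ is the limit of a subsequence. Next choose, inductively, open discs $\Delta_n\subset\{|z-z_n'|<1/n\}$ whose closures are disjoint from $K$ and from one another. This is possible because $z_n'$ lies outside the closures of the earlier discs and $K$ is nowhere dense.

Define $m$ and $\nu_0,\dots,\nu_3$ by the following table. In both cases \eqref{Eqn::Nu} holds and $\nu_0\ge1$.
\[
\begin{array}{c|c|c|c|c|c}
 &m&\nu_0&\nu_1&\nu_2&\nu_3\\\hline
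\eqref{Eqn::Five}&4&\nu_2&(k+1)(k+2)&(k+1)(k+2)(k+3)&(k+2)(k+3)\\
\eqref{Eqn::Two}&2&k+1&k+1&k(k+1)&1
\end{array}
\]
For each $n$, apply Proposition \ref{Prop::Key} with $\Delta=\Delta_n$ and $\eps=2^{-n}$. We obtain an integer $k_n\ge1$ and functions $a_n,b_n,c_n,\varphi_n\in C_c^\infty(\Delta_n)$. Set
\[
f_n:=e^{-(n+1)k_n}\overline{\varphi_n},\qquad\text{so that}\quad\|f_n\|_{C^n}\le e^{-nk_n}.
\]
Write $\eta_n:=y-y_n$, and let $\mathbf e_i$ denote the standard basis of $\C^r$. For \eqref{Eqn::Five}, define
\[
\sa:=\sum_n\eta_n^2a_n(z),\quad\sbb:=\sum_n\eta_n^3b_n(z),\quad\scc:=\sum_n\eta_n^2c_n(z),\quad F:=\sum_n\eta_n^{k_n+3}f_n(z)\,\mathbf e_4.
\]
For \eqref{Eqn::Two}, define
\[
\sa:=\sum_n\eta_na_n(z),\quad\sbb:=\sum_n\eta_n^2b_n(z),\quad\scc:=\sum_nc_n(z),\quad F:=\sum_n\eta_n^{k_n+1}f_n(z)\,\mathbf e_2.
\]

Let $R\ge1$ and $|y|\le R$, so that $|\eta_n|\le R+n$. The $z$-derivatives of order at most $n$ of the $n$th terms are bounded by $(R+n)^32^{-n}$ for the coefficients, and by $((R+n)^4e^{-n})^{k_n}$ for $F$. These bounds are summable, and Cauchy's estimates control the $y$-derivatives. So all the series converge to smooth functions on $\C^2$ which are holomorphic in $y$. On $\Delta_n\times\C$, only the $n$th term of each series can be nonzero.

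\medskip\noindent\textbf{Reduction to a scalar equation.}
Suppose $U$ solves \eqref{Eqn::MainSystem} near $P=(z_*,y_*)\in K\times\C$. By ellipticity $U$ is smooth, and it is holomorphic in $y$. Choose $\delta\in(0,1)$ so that $U$ and $g$ are defined, and \eqref{Eqn::MainSystem} holds, near the closed bidisc with center $P$ and radius $2\delta$. Let $C_U$ be a bound for $|U|$ on that bidisc.

From now on, $n$ runs through a subsequence with $(z_n',y_n)\to P$. We take $n$ so large that $\Delta_n\subset\{|z-z_*|<\delta\}$ and $|y_n-y_*|<\delta$. Write $k=k_n$ and $g_n(z):=g(z,y_n)$. For $z\in\Delta_n$, expand $U$ in powers of $\eta_n$, and let $u(z)$ be the coefficient of $\eta_n^k$ in $U_1$. By Cauchy's estimate,
\begin{equation}\label{Eqn::Cauchy}
\sup_{\Delta_n}|u|\le C_U\delta^{-k}.
\end{equation}
We claim that
\begin{equation}\label{Eqn::Mode}
\Lc_ku=\nu_0f_ng_n\quad\text{on }\Delta_n,
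\end{equation}
where $\Lc_k$ is the operator \eqref{Eqn::L} with coefficients $a_n,b_n,c_n$.

For \eqref{Eqn::Five}, let $u_2,u_3,u_4,u_5$ be the coefficients of $\eta_n^{k+1},\eta_n^{k+2},\eta_n^{k+3},\eta_n^{k+2}$ in $U_2,U_3,U_4,U_5$, respectively. The five equations $D_1U=gF$ give
\begin{gather*}
\db u=(k+1)u_2,\qquad\db u_2=(k+2)u_3,\qquad\db u_3=(k+3)u_4+\partial u_5,\\
\db u_4+b_nu+c_nu_2=f_ng_n,\qquad\db u_5+a_nu=0.
\end{gather*}
Hence
\[
\db^4u=(k+1)(k+2)\Big((k+3)\Big(f_ng_n-b_nu-\frac{c_n\db u}{k+1}\Big)-\partial(a_nu)\Big),
\]
which is \eqref{Eqn::Mode}. For \eqref{Eqn::Two}, let $u_2$ be the coefficient of $\eta_n^{k+1}$ in $U_2$. Then
\[
\db u=(k+1)u_2,\qquad\db u_2+\partial(a_nu)+kb_nu+c_nu_2=f_ng_n.
\]
Multiplying the second equation by $k+1$ again gives \eqref{Eqn::Mode}.

\medskip\noindent\textbf{Conclusion.}
Multiply \eqref{Eqn::Mode} by $\varphi_n$ and integrate by parts. By \eqref{Eqn::Cauchy} and Proposition \ref{Prop::Key} (iii),
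\[
\nu_0e^{-(n+1)k}\Big|\int|\varphi_n|^2g_n\Big|=\Big|\int u\,\Lc_k^t\varphi_n\Big|\le C_U\delta^{-k}e^{-(2n+1)k}.
\]
Since $\nu_0\geq1$, it follows that
\[
\Big|\int|\varphi_n|^2g_n\Big|\le C_U(\delta e^n)^{-k_n}.
\]
The right side tends to $0$ as $n\to\infty$. The left side tends to $|g(P)|$, because $|\varphi_n|^2$ is a probability density supported in $\Delta_n$. Thus $g(P)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor::Spencer}]
First let $d=4$, and apply Theorem \ref{Thm::Main} to \eqref{Eqn::Five} with $K=\R$. Suppose $g$ is holomorphic near $0$ and \eqref{Eqn::MainSystem} is solvable near $0$. Then $g$ vanishes on $\R\times\C$ near $0$, so its germ is zero.

For each holomorphic germ $g$, the pair $(gF,0)$ satisfies the compatibility condition $D_2(gF)=0$. Thus $g\mapsto[(gF,0)]$ is an injective linear map from holomorphic germs to the first cohomology at $0$. This proves (i).

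For (ii), regard $g$ as a sixth unknown, and set
\[
\widetilde D_1(U,g):=(D_1U-gF,\ \db g),\qquad\widetilde D_2:=\partial_{\bar y}.
\]
This is an elliptic normal system with constant principal symbol. It is integrable because $F$ is holomorphic in $y$. If $(U,g)$ is a solution on a ball centered at $0$, then $g$ is holomorphic and $U$ solves \eqref{Eqn::MainSystem}, so $g\equiv0$. On the other hand, formal solutions take all values, by Lemma \ref{Lemma::Formal} (ii).

For $d>4$, work on $\C^2\times\R^{d-4}$ and adjoin the operators $\partial_{t_1},\dots,\partial_{t_{d-4}}$ in the new variables, with zero right-hand sides. The enlarged systems are still elliptic, integrable, and normal, with constant principal symbol. Restricting a solution to $t=0$ gives a solution of the system on $\C^2$, so both conclusions persist.
\end{proof}

\end{document}
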